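\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sT}{\mathcal T}
\newcommand{\sW}{\mathcal W}
\newcommand{\sX}{\mathcal X}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\renewcommand{\P}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
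\newcommand{\HH}{\mathcal H}
\newcommand{\an}{{\rm an}}
\newcommand{\Sm}{{\rm Sm}}
\newcommand{\DM}{{\rm DM}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Spec}{{\rm Spec}\,}

\begin{document}

\title{Witt vector cohomology of reductions of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sX$ be a smooth or semistable projective scheme over a discrete valuation ring of mixed characteristic, with rationally connected generic fibre. We prove that the structure sheaf and the sheaf of Witt vectors of the special fibre have no higher cohomology, torsion included. There is no restriction on the dimension, the prime or the ramification. In particular, this holds for every smooth Fano variety which lifts to characteristic zero. More generally, a rationally connected fibration between two such models induces isomorphisms on these groups. For this, we prove an almost descent theorem for topologically nilpotent functions on Berkovich spaces and combine it with a recent theorem on the Lawson homology of one-cycles.
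\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A smooth projective rationally connected variety $X$ in characteristic zero satisfies $H^i(X,\sO_X)=0$ for $i>0$, by Hodge symmetry. In characteristic $p$ the known substitute is Esnault's theorem \cite{Es}: if $X$ is rationally chain connected, then the groups $H^i(X,W\sO_X)$, $i>0$, are torsion. The torsion need not vanish, as unirational K3 surfaces show, and nothing follows for $H^i(X,\sO_X)$.

In this paper we show that the torsion vanishes for all varieties which arise as reductions of rationally connected varieties.

\subsection{}
Let $R$ be a discrete valuation ring with fraction field $K$ of characteristic zero and residue field $k$ of characteristic $p>0$. An $R$-scheme is \emph{semistable} if \'etale locally it is smooth over $R[x_1,\dots,x_r]/(x_1\cdots x_r-\pi)$, with $\pi$ a uniformizer. Smooth $R$-schemes are semistable.

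\begin{introthm}[Corollary~\ref{absolute}]\label{thm1}
Let $\sX$ be a projective semistable $R$-scheme such that $\sX_K$ is rationally connected. Then for all $i,n\ge 1$
\[H^i(\sX,\sO_\sX)=H^i(\sX_k,\sO_{\sX_k})=H^i(\sX_k,W_n\sO_{\sX_k})=H^i(\sX_k,W\sO_{\sX_k})=0.\]
\end{introthm}

We do not assume that the special fibre is separably rationally connected.

\begin{introcor}[Corollary~\ref{fano}]\label{cor1}
Let $X$ be a smooth Fano variety in characteristic $p$ which lifts to a discrete valuation ring of characteristic zero. Then $H^i(X,\sO_X)=0$ and $H^i(X,W\sO_X)=0$ for all $i>0$.
\end{introcor}

Kodaira vanishing fails for Fano varieties in characteristic $p$ \cite{To2}. The theorem of Deligne and Illusie \cite{DI} yields Corollary \ref{cor1} if $\dim X\le p$ and the lift is unramified. Without a lift, the vanishing is known for Fano threefolds (see \cite{SB}), and Gounelas \cite{Go} proved $H^1(X,\sO_X)=0$ for separably rationally connected $X$.

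\subsection{}
Theorem \ref{thm1} is a special case of a statement on fibrations.

\begin{introthm}[Theorem~\ref{models}]\label{thm2}
Let $f:\sX\to\sB$ be a morphism of projective semistable $R$-schemes with geometrically connected generic fibres. Suppose that $f_K$ is dominant with rationally connected generic fibre. Then $f^*$ induces isomorphisms
\[H^i(\sB,\sO)\cong H^i(\sX,\sO),\qquad H^i(\sB_k,W_n\sO)\cong H^i(\sX_k,W_n\sO)\]
for all $i\ge0$ and $n\ge1$, and likewise for $W\sO$.
\end{introthm}

Chatzistamatiou and R\"ulling \cite{CR} treat rationally connected fibrations in characteristic $p$ modulo torsion, and they control the torsion for birational maps. Berthelot, Esnault and R\"ulling \cite{BER} pass from the generic to the special fibre of a regular model, again modulo torsion.

The two usual ways of reaching the torsion are blocked here. A decomposition of the diagonal exists only after multiplication by an integer, which can be divisible by $p$ \cite{To1}. And torsion in the cohomology of the special fibre can be invisible in the \'etale cohomology of the generic fibre \cite[\S2]{BMS}.

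\subsection{}
We work instead on the generic fibre. Let $C$ be a complete algebraically closed $p$-adic field as in \ref{conventions}. For a smooth $C$-scheme $Y$ set
\[E(Y)=R\Gamma(Y^\an,\sO^{\circ\circ}/p\,\sO^{\circ\circ}),\]
where $\sO^{\circ\circ}$ is the sheaf of functions of absolute value $<1$. We call a smooth morphism $W\to Y$ a \emph{disc cover} if it is surjective on points with values in the completed residue fields of discs over algebraically closed extensions of $C$ (Definition \ref{disc-cover}). Our main technical result is the following.

\begin{introthm}[Theorem~\ref{descent}]\label{thm3}
For every disc cover $W\to Y$, the map from $E(Y)$ to the total complex of
\[E(W)\to E(W\times_YW)\to E(W\times_YW\times_YW)\to\cdots\]
is an almost isomorphism.
\end{introthm}

The proof has three steps. Severi--Brauer fibrations do not change $E$, so we may pass to a valued field $F$ over which all symbols split. The differentials of such a field have rank at most one, and Taylor expansion in the remaining direction spreads an $F$-point of $Y$ out to a disc. The points of this disc lift to $W$ after a finite extension of $F$, and by evaluating at a well-chosen point of the disc we make the different of this extension arbitrarily small.

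\subsection{}
The complex $E$ is a birational motive in the sense of Kahn and Sujatha \cite{KS}. By Theorem \ref{thm3} it only depends on the values of a birational motive on function fields of curves. We compute these values with the theorem of Graber, Harris and Starr \cite{GHS} and with the Lawson homology theorem of the recent preprint \cite{L}, stated as Theorem \ref{lawson} below. Theorems \ref{thm1} and \ref{thm2} depend on \cite{L}; Theorem \ref{thm3} does not. For related work on one-cycles see \cite{HW,TX}, and for birational lattices in the cohomology of $\sO$ see \cite{MRS}.

Since we pass to $C$, our method does not cover arbitrary regular models.

\subsection{}
In Section 1 we compare $E$ with the cohomology of models, treat Severi--Brauer varieties and construct transfers. Section 2 contains the valuation theory. In Section 3 we prove Theorem \ref{thm3}, and in Section 4 we deduce the other results.

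\subsection{Notation and general conventions}\label{conventions}
We fix a complete algebraically closed field $C$ of characteristic zero, with a rank one valuation of residue characteristic $p$. We assume that $C$ has a countable dense subset. We fix a multiplicative system of elements $p^a\in C$, $a\in\Q$. The letters $\epsilon,\delta,\eta$ denote positive rational numbers.

A \emph{valued field} is a complete rank one extension $F$ of $C$. Its valuation ring is $F^\circ$, with maximal ideal $F^{\circ\circ}$. We set $\fm=C^{\circ\circ}$. A $C^\circ$-module, or an element of it, is \emph{almost zero} if it is killed by $\fm$. A map of complexes is an \emph{almost isomorphism} if its cone has almost zero cohomology. For a complex $D$ we write $D/p$ for the cone of $p$.

We denote by $\Sm$ the category of smooth quasi-projective $C$-schemes. A \emph{rationally connected} variety is smooth, projective and geometrically rationally connected. Analytic spaces are good Berkovich spaces, $\HH(z)$ is the completed residue field at $z$, and $\B_F$ is the closed unit disc over $F$. We use the following standard facts \cite[2.1.5, 2.3.3, 3.4.1]{Be}.
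\begin{enumerate}
\item[(H1)] If $F_0$ is a dense henselian subfield of a valued field $F$ and $Z$ is smooth over $F_0$, then $Z(F_0)$ is dense in $Z(F)$.
\item[(H2)] Let $W\to Y$ be smooth and let $Z$ be an analytic space mapping to $Y$. If the induced $\HH(z)$-point of $Y$ lifts to $W$, then the map lifts on a neighbourhood of $z$.
\item[(H3)] An \'etale morphism of varieties with $z\mapsto t$ restricts to a finite \'etale map of degree $[\HH(z):\HH(t)]$ between arbitrarily small analytic neighbourhoods of $z$ and $t$.
\end{enumerate}

\section{Topologically nilpotent functions}

\subsection{The sheaf $\sA$}
On an analytic space $Z$ over a valued field, let $\sO^{\circ\circ}$ be the sheaf of functions $f$ with $|f(z)|<1$ for all $z$. Set $\sA=\sO^{\circ\circ}/p\,\sO^{\circ\circ}$. Its stalks are
\[\sA_z=\HH(z)^{\circ\circ}/p\,\HH(z)^{\circ\circ}.\]
Hence the restriction of $\sA$ to a fibre of a morphism is the sheaf $\sA$ of that fibre. If $\pi:Z\to T$ is topologically proper, proper base change gives
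\begin{equation}\label{pbc}
(R\pi_*\sA)_t=R\Gamma(Z_{\HH(t)},\sA).
\end{equation}

Let $Z$ be smooth and projective over a valued field $F$. A \emph{model} of $Z$ is a flat projective $F^\circ$-scheme with generic fibre $Z$. Models are finitely presented, and the admissible blow-ups of one model are cofinal among them. Set
\[D(Z)=\varinjlim_{\sZ}R\Gamma(\sZ,\sO),\qquad D^i(Z)=H^i(D(Z)).\]
The adic space of $Z$ is the limit of the special fibres of the models, and $\sO^+/p$ is the colimit of the sheaves $\sO_\sZ/p$. The sheaf $\fm\otimes\sO^+/p$ is overconvergent and corresponds to $\sA$. Therefore (see \cite[Ch.~II]{FK}, \cite[\S8]{Hu})
\begin{equation}\label{compare}
R\Gamma(Z^\an,\sA)=\fm\otimes_{C^\circ}D(Z)/p.
\end{equation}
The same formula holds over an open subset of the special fibre of a fixed model.

\subsection{Traces}
Let $\sW,\sT$ be models of smooth projective $F$-varieties $W,T$, and let $q:\sW\times\sT\to\sT$ be the projection. Fix $a\in H^i(\sW,\sO)$. Let $P$ be a \emph{$\sT$-perfect} complex on $\sW\times\sT$, that is, pseudo-coherent and of finite Tor-dimension over $\sT$. Then $a$ acts on the perfect complex $Rq_*P$. We denote by
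\[t(P)\in D^i(T)/\{\text{almost zero elements}\}\]
the class of $\tr(a\,|\,Rq_*P)\in H^i(\sT,\sO)$. It is unchanged by derived pull-back to a finer model of $T$. It is additive in $P$, because $a$ also acts on filtered complexes \cite[V.3.7]{Il}.

\begin{lemma}\label{trace}
If a morphism $P\to P'$ of $\sT$-perfect complexes is a quasi-isomorphism on the generic fibre, then $t(P)=t(P')$.
\end{lemma}

\begin{proof}
Let $G$ be a coherent sheaf on $W\times T$ which is flat over $T$. A \emph{lattice} in $G$ is a finitely presented extension of $G$ to $\sW\times\sT'$ which is flat over $\sT'$, for some model $\sT'$ dominating $\sT$. By \cite[5.2.2]{RG}, any extension of finite type becomes a lattice after pulling back to a finer model of $T$ and dividing by the $p$-power torsion.

We claim that $t(\sG_1)=t(\sG_2)$ for any two lattices in $G$. We may assume that they live on the same model and, after scaling, that $\sG_1\subset\sG_2$. Fix $\epsilon$ and put $\sG^{(j)}=\sG_1+p^{j\epsilon}\sG_2$. Then $\sG^{(0)}=\sG_2$, $\sG^{(j)}=\sG_1$ for $j\gg0$, and
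\[p^\epsilon\sG^{(j)}\subset\sG^{(j+1)}\subset\sG^{(j)}.\]
After flattening, all these sheaves are lattices. Two consecutive ones are related by maps $\alpha,\beta$ with $\alpha\beta=p^\epsilon$ and $\beta\alpha=p^\epsilon$. These maps commute with $a$. By cyclicity of the trace, $p^\epsilon$ kills the difference of two consecutive traces. Hence it kills the difference of the traces for $\sG_1$ and $\sG_2$ in $D^i(T)$. As $\epsilon$ is arbitrary, the claim follows. We write $t(G)$ for the common value.

The function $t(G)$ is additive on short exact sequences of $T$-flat sheaves. Indeed, choose a lattice in the middle term and flatten its image in the quotient; then the kernel is a lattice too. So the alternating sum of $t$ over a bounded exact complex of $T$-flat sheaves is zero.

Finally, resolve the cone of $P\to P'$ by vector bundles and truncate far to the left. This represents it by a bounded complex of lattices which is exact on the generic fibre.
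\end{proof}

\subsection{Acyclicity}
For smooth reduction, results of the following kind go back to Bartenwerfer and van der Put \cite{Ba,vdP}.

\begin{proposition}\label{acyclic}
Let $\sX$ be a model of a smooth projective $F$-variety $X$. Suppose that one of the following holds:
\begin{enumerate}
\item $\sX$ is smooth over $F^\circ$;
\item $F$ is the completed algebraic closure of a complete discretely valued field $K$, and $\sX$ is the base change of a projective semistable $\sO_K$-scheme.
\end{enumerate}
Then $R\Gamma(\sX,\sO)\to D(X)$ is an almost isomorphism.
\end{proposition}

\begin{proof}
Consider first any morphism $\mu:\sW\to\sX'$ of finite Tor-dimension between models of $X$. The complex $R\mu_*\sO$ is perfect of rank one. Thus $\tr_\mu(a)=\tr(a\,|\,R\mu_*\sO)$ is a left inverse of $\mu^*$ on cohomology. On $\sW\times\sW$ consider the natural map
\[P=L(\mu\times\mu)^*\sO_{\Delta_{\sX'}}\longrightarrow\sO_{\Delta_\sW}.\]
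Both complexes are perfect over the second factor, and they agree on the generic fibre. We have $Rq_*P=L\mu^*R\mu_*\sO$, compatibly with the action of $a\in H^i(\sW,\sO)$. So Lemma \ref{trace} shows that $a-\mu^*\tr_\mu(a)$ is almost zero in $D^i(X)$.

In case (1), every morphism of models $\sW\to\sX$ has finite Tor-dimension, since its graph is a regular immersion into the flat $\sX$-scheme $\sW\times\sX$. The assertion follows.

In case (2), write $\sX=\sX_0\otimes F^\circ$ and let $L/K$ be finite. The scheme $\sX_0\otimes\sO_L$ is log regular. It has a projective resolution $\rho:\sX'_L\to\sX_0\otimes\sO_L$ which is an isomorphism on the generic fibre and satisfies $R\rho_*\sO=\sO$ (\cite[10.4, 11.3]{Ka}, \cite{Ni}). Every admissible ideal on $\sX$ is defined over some $\sO_L$, because it contains a power of $p$. So every model is dominated by the base change of a blow-up of some $\sX'_L$. Such a blow-up has finite Tor-dimension, as $\sX'_L$ is regular. We conclude by the first paragraph with $\sX'=\sX'_L\otimes F^\circ$.
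\end{proof}

In the next proof, the Euler characteristic $\chi(\sO)=1$ takes the place of a zero-cycle of degree one. Compare \cite{ELW}.

\begin{proposition}\label{SB}
Let $\pi:T'\to T$ be a Severi--Brauer scheme over a variety over a valued field. Then $\sA\cong R\pi^\an_*\sA$.
\end{proposition}

\begin{proof}
For a projective bundle this follows from \eqref{pbc}, \eqref{compare} and Proposition \ref{acyclic}(1). In general, let $W$ be a Severi--Brauer variety over a valued field $F$. We have $D^0(W)=F^\circ$, and it suffices to show that $D^i(W)$ is almost zero for $i>0$.

The projection $W\times W\to W$ is a projective bundle. So $D(W)\to D(W\times W)$ is an almost isomorphism modulo $p$. It is an isomorphism after inverting $p$, hence it is an almost isomorphism. The same then holds for restriction to the diagonal. Therefore, for $a\in H^i(\sW,\sO)$ on a model $\sW$, the difference $a_1-a_2$ of its two pull-backs is almost zero in $D^i(W\times W)$.

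Fix $\epsilon$ and choose a model $\sZ\to\sW\times\sW$ on which $p^\epsilon a_1=p^\epsilon a_2$. By flattening the second projection, we may assume that there is a model $\sT\to\sW$ such that $\sZ$ is flat over $\sT$. Let $\nu:\sZ\to\sW\times\sT$ be the resulting map. Lemma \ref{trace} gives $t(R\nu_*\sO)=t(\sO)$. The right hand side comes from $H^i(\Spec F^\circ,\sO)=0$. On the other hand $R(q\nu)_*\sO$ has rank $\chi(W,\sO)=1$, so the trace of $a_2$ on it is $a$. Hence $p^\epsilon a$ is almost zero in $D^i(W)$, for every $\epsilon$.
\end{proof}

\subsection{Transfers}
Put $\Lambda=\Z/p$. For a field $k$ of characteristic zero, $\DM(k)$ denotes Voevodsky's unbounded category of \emph{effective} motives with coefficients in $\Lambda$ (cf.~\cite{MVW}). For $Y\in\Sm$, let $E(Y)$ be the complex of global sections of the cosimplicial Godement resolution of $\sA$ on $Y^\an$. It is a complex of presheaves of $C^\circ/p$-modules in degrees $\ge0$.

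\begin{proposition}\label{motive}
The complex $E$ has transfers, satisfies Nisnevich descent and is $\A^1$-invariant. As an object of $\DM(C)$, it satisfies $\RHom(N(1),E)=0$ for all $N\in\DM(C)$.
\end{proposition}

\begin{proof}
\emph{Transfers.} We use the method of \cite[\S6]{SV}. For $Y$ normal and quasi-projective, let $G^n(Y)$ be the group of global sections of the $n$-th Godement sheaf of $\sO^{\circ\circ}$. Then $E^n=G^n/p$. If $\pi:Y\to Y/\Gamma$ is the quotient by a finite group, then $\sO^{\circ\circ}=(\pi_*\sO^{\circ\circ})^\Gamma$. The Godement functor commutes with finite direct images and with $\Gamma$-invariants. So $G^n(Y/\Gamma)=G^n(Y)^\Gamma$.

For $s\in G^n(X)$, the sum of the pull-backs of $s$ to $X^d$ therefore descends uniquely to ${\rm Sym}^dX$. An effective finite correspondence of degree $d$ from $Y$ to $X$ is a morphism $Y\to{\rm Sym}^dX$ \cite[6.8]{SV}, and we let it act by pulling back this section. Compatibility with sums and composition is an identity on ${\rm Sym}^dX\times{\rm Sym}^eX$, respectively on ${\rm Sym}^d{\rm Sym}^eX$. It can be checked on $X^{d+e}$, respectively on $X^{de}$, where it is clear.

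\emph{Descent.} Let $V\to Y$ be \'etale and an isomorphism over a closed subscheme $Z$. By (H3) it is a local analytic isomorphism along $Z^\an$. So the cohomology of $\sA$ with supports in $Z^\an$ is the same for $V$ and $Y$.

\emph{Homotopy invariance.} Let $\mu:\sW\to\P^1_{F^\circ}$ be an admissible blow-up. Then $\mu_*\sO=\sO$, the fibres of $\mu$ have dimension $\le1$, and $\mu$ is an isomorphism outside finitely many closed points. Hence $H^1(\sW,\sO)$ is the sum of the stalks of $R^1\mu_*\sO$. By Proposition \ref{acyclic}, the colimit of the sheaves $R^1\mu_*\sO$ is almost zero. Restricting to $\A^1$ we get
\[R\Gamma(\B_F,\sA)=\fm\otimes F^\circ[u]/p.\]
Restriction to the disc of radius $|p|$ sends $u$ to $pu$, so it factors through the constants. By \eqref{pbc}, the projective system $R\Gamma(Y^\an\times\{|u|\le|p|^{-n}\},\sA)$ is therefore pro-isomorphic to $E(Y)$. Its derived limit is $E(Y\times\A^1)$.

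Finally, $E(Y\times\P^1)\cong E(Y)$ by Proposition \ref{SB}. This proves the last assertion for the generators $N=M(Y)$, hence for all $N$.
\end{proof}

\section{Valued fields of differential rank one}

\subsection{Differential rank}
For a valued field $F$ we write $\Omega_F=\Omega^1_{F^\circ/C^\circ}$. Since $C$ is algebraically closed, this module is torsion free, and the cotangent complex $L_{F^\circ/C^\circ}$ is $\Omega_F[0]$ \cite[6.5.8, 6.5.20]{GR}. For $\omega\in\Omega_F$ put
\[v(\omega)=\sup\{a\in\Q_{\ge0}\mid\omega\in p^a\Omega_F\}.\]
If $\Omega_F$ is not $p$-divisible, then for every $\eta$ there is $\tau\in F^\circ$ with $v(d\tau)<\eta$. Otherwise we would have $\Omega_F=p^{\eta/2}\Omega_F$.

\begin{definition}
A valued field $F$ has \emph{differential rank $\le1$} if $\bigwedge^2\Omega_F$ is $p$-divisible.
\end{definition}

The torsion free module $\bigwedge^j\Omega_F$ is $p$-divisible if and only if it equals $\Omega^j_{F/C}$. Hence this property passes to finite extensions of $F$.

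\begin{lemma}\label{rank}
\begin{enumerate}
\item If $K_2(F)=pK_2(F)$, then $F$ has differential rank $\le1$.
\item If $F$ has differential rank $\le1$ and $v(\omega)<\eta$, then $p^\eta\Omega_F\subset F^\circ\omega+p^N\Omega_F$ for all $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any $a\in F^\times$ can be scaled by an element of $C^\times$ so that $|p|\le|a|\le1$. Thus $d\log a\in p^{-1}\Omega_F$. The image of $d\log:K_2(F)\to\Omega^2_{F/C}$ is therefore a $p$-divisible subgroup of $p^{-2}\bigwedge^2\Omega_F$, and so lies in $\bigcap_Np^N\bigwedge^2\Omega_F$. The elements $da\wedge db=ab\cdot d\log\{a,b\}$, with $a,b\in F^\circ$ non-zero, generate $\bigwedge^2\Omega_F$.

(2) Let $\omega'\in\Omega_F$ and $N>\eta$. There is a finitely generated, hence free, submodule $M$ containing $\omega,\omega'$ such that $\omega\wedge\omega'\in p^{2N}\bigwedge^2M$. By elementary divisors there are $a,b\in F^\circ$, one of them a unit, with $a\omega+b\omega'\in p^NM$. If $b$ is a unit we are done. If $a$ is a unit, then $\omega\in(b,p^N)\Omega_F$. So $b$ divides $p^\eta$, and we are done again.
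\end{proof}

\subsection{Traces and Taylor expansions}
If $L/F$ is a finite extension of valued fields, then for every $\eta$ there is a basis $b_1,\dots,b_d\in L^\circ$ with
\begin{equation}\label{basis}
p^\eta L^\circ\subset F^\circ b_1+\dots+F^\circ b_d.
\end{equation}
This is the existence of almost orthonormal bases in finite dimensional normed spaces.

\begin{lemma}\label{different}
Let $L/F$ be a finite extension of valued fields of differential rank $\le1$. Suppose that $\Omega_L$ is $p$-divisible, or that $v(d\tau)<\eta$ in $\Omega_L$ for some $\tau\in F^\circ$. Then $p^{2\eta}\in\Tr_{L/F}(L^\circ)$.
\end{lemma}

\begin{proof}
Let $I$ be the kernel of $L^\circ\otimes_{F^\circ}L^\circ\to L^\circ$. The module $I/I^2=\Omega^1_{L^\circ/F^\circ}$ is killed by a power of $p$, because $p^NL^\circ\subset F^\circ[\theta]$ for an integral primitive element $\theta$ and some $N$. By Lemma \ref{rank}(2) it is killed by $p^\eta$.

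Put $d=[L:F]$ and $\epsilon=\eta/(2d+1)$. By the same lemma there is $b_0\in L^\circ$ with $p^\epsilon\Omega^1_{L^\circ/F^\circ}\subset L^\circ db_0$. (If $\Omega_L$ is $p$-divisible, then $I/I^2=0$ and both statements are trivial.) Choose $b_1,\dots,b_d$ as in \eqref{basis} for $\epsilon$, and put $z_j=b_j\otimes1-1\otimes b_j$. Then $p^\epsilon I\subset(z_1,\dots,z_d)$, and
\[p^\eta z_0\in I^2,\qquad p^\epsilon z_j-\lambda_jz_0\in I^2\quad(1\le j\le d)\]
for suitable $\lambda_j$. Multiply these relations by $p^\epsilon$. We obtain a square matrix which kills the vector $(z_0,\dots,z_d)$ and is triangular modulo $I$. Its determinant $\Delta$ is congruent to $p^{\eta+(2d+1)\epsilon}=p^{2\eta}$ modulo $I$, and it kills $I[1/p]$.

Hence $\Delta=p^{2\eta}e$ in $L\otimes_FL$, where $e$ is the idempotent of the diagonal. Write $\Delta=\sum x_i\otimes y_i$ with $x_i,y_i\in L^\circ$. Since $(\Tr\otimes1)(e)=1$, we get $p^{2\eta}=\sum\Tr(x_i)y_i$. So some $\Tr(x_i)$ divides $p^{2\eta}$.
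\end{proof}

The following is Newton's method, in the form familiar from almost ring theory \cite{GR}.

\begin{lemma}\label{taylor}
Let $F$ have differential rank $\le1$, and let $\tau\in F^\circ$ satisfy $v(d\tau)<\eta$. Then there is a homomorphism of $C^\circ$-algebras $\Phi:F^\circ\to F^\circ\langle u\rangle$ with
\[\Phi(\tau)=\tau+p^{5\eta}u,\qquad\Phi(x)\equiv x\mod p^{3\eta}\quad\text{for all }x\in F^\circ.\]
\end{lemma}

\begin{proof}
We view $F^\circ$ and $A=F^\circ\langle u\rangle$ as $C^\circ[T]$-algebras via $T\mapsto\tau$ and $T\mapsto\tau+p^{5\eta}u$. The cotangent complex of $F^\circ$ over $C^\circ[T]$ is the module $Q=\Omega_F/F^\circ d\tau$. Its torsion submodule is killed by $p^\eta$, and so is $Q/p^NQ$ by Lemma \ref{rank}(2). Thus $p^{2\eta}$ kills
\[\Ext^1_{F^\circ}(Q,J)=\Ext^1_{F^\circ/p^N}(Q\otimes^LF^\circ/p^N,J)\]
for every $N$ and every $F^\circ/p^N$-module $J$.

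Let $\phi:F^\circ\to A/p^a$ be a $C^\circ[T]$-algebra map with $a>4\eta$. Consider the natural map of square-zero extensions
\[(A/p^{2a-2\eta}\to A/p^a)\longrightarrow(A/p^{2a-4\eta}\to A/p^{a-2\eta}).\]
Both kernels are isomorphic to $A/p^{a-2\eta}$, and the induced map between them is multiplication by $p^{2\eta}$. It kills the obstruction to lifting $\phi$. So there is a $C^\circ[T]$-algebra map $F^\circ\to A/p^{2a-4\eta}$ congruent to $\phi$ modulo $p^{a-2\eta}$.

Start with the inclusion and $a=5\eta$, and iterate. The number $a-4\eta$ doubles at each step, so the maps converge to the required $\Phi$.
\end{proof}

\subsection{Disc covers}

\begin{definition}\label{disc-cover}
A \emph{disc field} is a valued field of the form $\HH(x)$, where $x\in\B_{C'}$ and $C'$ is an algebraically closed valued field. A \emph{disc cover} of $Y\in\Sm$ is a family of smooth morphisms $W_\lambda\to Y$ in $\Sm$ such that, with $W=\coprod W_\lambda$, the map $W(H)\to Y(H)$ is surjective for every disc field $H$.
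\end{definition}

Disc covers are stable under base change and under finite fibre products over $Y$.

\begin{proposition}\label{local}
Let $W\to Y$ be a disc cover, $F$ a valued field of differential rank $\le1$, and $y\in Y(F)$. For every $\epsilon$ there is a finite extension $L/F$ such that $p^\epsilon\in\Tr_{L/F}(L^\circ)$ and $y$ lifts to $W(L)$.
\end{proposition}

\begin{proof}
Suppose that $\Omega_F$ is $p$-divisible. The map $W\to Y$ is surjective, so $y$ lifts over some finite extension $L$. Lemma \ref{different} applies to $L/F$ with any $\eta$.

Otherwise put $\eta=\epsilon/12$, and choose $\tau$ and $\Phi$ as in Lemma \ref{taylor}. Composing $y$ with $\Phi$ gives $\gamma\in Y(F\langle u\rangle)$. For a finite extension $L/F$ inside $\bar F$, let $O_L\subset\B_L$ be the set of points $x$ such that the $\HH(x)$-point induced by $\gamma$ lifts to $W$. It is open by (H2).

Let $C'$ be the completion of $\bar F$. For $x'\in\B_{C'}$ with images $x_L\in\B_L$, the union of the fields $\HH(x_L)$ is henselian and dense in the disc field $\HH(x')$. By (H1), we have $x_L\in O_L$ for some $L$. So the preimages of the $O_L$ form a directed open cover of the compact space $\B_{C'}$. Hence $O_L=\B_L$ for some $L$, which we fix.

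For $s\in L^\circ$, let $\iota_s:F\to L$ be $\Phi$ followed by evaluation at $u=s$. By the choice of $L$, the image of $y$ under $\iota_s$ lifts to $W(L)$. The map $\iota_s$ is $C$-linear and sends $F^\circ$ into $L^\circ$, so it is isometric. With $b_j$ as in \eqref{basis}, we have
\[p^\eta L^\circ\subset\textstyle\sum_j\iota_s(F^\circ)b_j+p^{3\eta}L^\circ.\]
By successive approximation, $p^\eta L^\circ\subset\sum_j\iota_s(F^\circ)b_j$. Thus $\iota_s$ makes $L$ a finite extension of $F$.

It remains to choose $s$. If $\Omega_L$ is $p$-divisible, or if $v(d\tau)<6\eta$ in $\Omega_L$, take $s=0$. Otherwise take $s$ with $v(ds)<\eta$. Then
\[v(d\,\iota_s(\tau))=v(d\tau+p^{5\eta}ds)<6\eta.\]
In each case Lemma \ref{different} shows that $p^{12\eta}$ is the trace of an element of $L^\circ$ for the extension $\iota_s:F\to L$.
\end{proof}

\section{Almost descent}

\subsection{The descent theorem}
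For $W\to Y$ we write $W^{[n]}$ for the $n$-fold fibre power over $Y$, with $W^{[0]}=Y$.

\begin{thm}\label{descent}
For every disc cover $W\to Y$, the total complex of
\[E(Y)\to E(W^{[1]})\to E(W^{[2]})\to\cdots\]
has almost zero cohomology.
\end{thm}

\begin{proof}
For $T\to Y$ in $\Sm$ and $U\subset T^\an$ open, let $\sC(U)$ be the analogous total complex. It is formed with the Godement resolutions of $\sA$ on the preimages of $U$ in $(W^{[n]}\times_YT)^\an$. Then $\sC$ is a complex of flasque sheaves on $T^\an$ in degrees $\ge0$. It suffices to show that its cohomology sheaves are almost zero for all $T$.

Suppose not, and let $j$ be the smallest degree in which this fails for some $T$. By minimality, a class in $H^j(\sC(U))$ all of whose germs vanish is almost zero. Choose $T_0$, a point $t_0\in T_0^\an$, a number $\delta$ and a germ $h_0\in H^j(\sC)_{t_0}$ such that $p^\delta h_0$ is not almost zero. Call a germ $h$ \emph{large} if $p^\delta h$ is not almost zero.

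\emph{Step 1.} Let $h$ be a large germ at $t\in T^\an$, and let $\pi:T'\to T$ be a Severi--Brauer scheme. We claim that $\pi^*h$ is large at some point over $t$.

If not, then for each $\eta$ all germs of $p^{\delta+\eta}\pi^*h$ along the fibre over $t$ vanish. Since $\pi$ is proper, they vanish on $\pi^{-1}(U)$ for some neighbourhood $U$ of $t$. So this class is almost zero in $H^j(\sC(\pi^{-1}U))$. The latter group equals $H^j(\sC(U))$, by Proposition \ref{SB} applied over each $W^{[n]}\times_YT$. Thus $p^{\delta+2\eta}h=0$ for all $\eta$, a contradiction.

\emph{Step 2.} Each field $\HH(t)$ has a countable dense subset, and its $p$-th powers are open. So $\HH(t)^\times/p$ is countable, and its elements are represented by units on Zariski neighbourhoods of $t$. The symbol algebra of degree $p$ of two such units splits at every point of its Severi--Brauer scheme.

By Step 1 and a diagonal enumeration, we obtain a tower $(T_n,t_n)_{n\ge0}$ of Severi--Brauer schemes over Zariski neighbourhoods with the following properties. The pull-back $h_n$ of $h_0$ is large at $t_n$, and every symbol algebra of degree $p$ over $\HH(t_n)$ splits over some $\HH(t_m)$. Let $F$ be the completion of $\bigcup\HH(t_n)$. Then $F^\times/p=\varinjlim\HH(t_n)^\times/p$, so all such algebras over $F$ are split. Hence $K_2(F)=pK_2(F)$ by \cite{MS}, and $F$ has differential rank $\le1$ by Lemma \ref{rank}.

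\emph{Step 3.} Apply Proposition \ref{local} to the $F$-point of $Y$ and some $\epsilon<\delta$. We get a finite extension $L/F$ over which this point lifts to $W$, and $g\in L^{\circ\circ}$ with $|\Tr(g)|>|p^\delta|$.

By Krasner's lemma, $L=L_n\otimes_{\HH(t_n)}F$ for a compatible system of finite extensions $L_n/\HH(t_n)$, $n\gg0$. The union of the $L_n$ is henselian and dense in $L$. By (H1) and approximation, we may assume that the lift and $g$ are defined over some $L_n$.

Again by Krasner's lemma, $L_n=\HH(t')$ for a point $t'$ over $t_n$ in an \'etale $T_n$-scheme. By (H2) and (H3) there is a finite \'etale map $\rho:U'\to U$ of small neighbourhoods of $t'$ and $t_n$ such that $U'\to Y^\an$ lifts to $W^\an$. This lift contracts the \v Cech complex, so $\sC(U')$ is acyclic. Approximate $g$ by a function near $t'$, multiply it by $p^\delta/\Tr_\rho(g)$, and shrink $U$. We obtain $g\in\sO^{\circ\circ}(U')$ with $\Tr_\rho(g)=p^\delta$.

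The maps $\Tr_\rho(g\,\cdot):\rho_*\sA\to\sA$ are compatible with base change over $U$, and Godement resolutions commute with finite direct images. They define a map $\sC(U')\to\sC(U)$ whose composition with $\rho^*$ is $p^\delta$. Hence $p^\delta h_n=0$. This contradicts the fact that $h_n$ is large.
\end{proof}

\subsection{Negligible presheaves}
A presheaf of abelian groups on $\Sm$ is \emph{negligible} if each of its sections vanishes on all members of some disc cover.

\begin{corollary}\label{ext}
If $\sF$ is negligible, then the groups $\Ext^i(\sF,E)$, computed in presheaves of abelian groups, are almost zero.
\end{corollary}

\begin{proof}
For a disc cover, let $Q_W$ be the cokernel of $\bigoplus\Z[W_\lambda]\to\Z[Y]$. The \v Cech complex is a projective resolution of $Q_W$. So the assertion for $Q_W$ is Theorem \ref{descent}, and it follows for direct sums of such presheaves.

These direct sums are negligible, because disc covers are stable under base change and finite fibre products. Every negligible presheaf is a quotient of such a sum, and the kernel is again negligible. Thus $\sF$ has a left resolution by such sums. We conclude since $E$ is bounded below.
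\end{proof}

We extend presheaves on $\Sm$ to filtered limits of smooth affine schemes by taking colimits.

\begin{lemma}\label{negligible}
Let $\sF$ be a homotopy invariant Nisnevich sheaf of $\Lambda$-modules with transfers on $\Sm$. Suppose that $\sF(F_0)=0$ whenever $F_0$ has transcendence degree $\le1$ over an algebraically closed extension of $C$. Then $\sF$ is negligible.
\end{lemma}

\begin{proof}
By rigidity \cite[4.4]{SV}, the value of $\sF$ on the henselization of a smooth scheme at a point equals its value on the residue field.

Let $c\in\sF(Y)$, and let $H=\HH(x)$ be a disc field, with $x\in\B_{C'}$. By rigidity on $Y_H$ and the implicit function theorem, the map $Y(H)\to\sF(H)$, $y\mapsto y^*c$, is locally constant. Let $F_0$ be the algebraic closure of $C'(u(x))$ in $H$. It is dense and henselian. The map vanishes on $Y(F_0)$, so it vanishes identically by (H1).

Hence every $y\in Y(H)$ factors through a morphism $T\to Y$ in $\Sm$ which kills $c$. The pull-back of $c$ to $T\times Y$ vanishes on the graph of this morphism. By rigidity it vanishes on a Nisnevich neighbourhood of the point of the graph defined by $y$. This neighbourhood is smooth over $Y$, and $y$ lifts to it. So the smooth morphisms which kill $c$ form a disc cover.
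\end{proof}

\section{Rationally connected fibrations}

\subsection{Birational motives}\label{slices}
Let $k$ be a field of characteristic zero. For $M\in\DM(k)$, let $s_0M$ be the cone of $\underline{\rm Hom}(\Lambda(1),M)(1)\to M$. We use the following standard properties \cite{HK,KS}.
\begin{enumerate}
\item The objects $N(1)$ form a triangulated subcategory, and $\RHom(N(1),s_0M)=0$.
\item If $U$ is a dense open subset of a smooth scheme $Y$, then the cone of $M(U)\to M(Y)$ has the form $N(1)$. In particular $E(Y)\cong E(U)$, by Proposition \ref{motive}.
\item The functor $s_0$ commutes with field extensions. It preserves complexes whose homology sheaves vanish in negative degrees.
\end{enumerate}

Now let $k$ be algebraically closed, and put $\omega(M)=\RHom(\Lambda,M)$. By Suslin rigidity, $\omega$ is the \'etale homology realization \cite[Lectures 9, 10]{MVW}. In particular it is monoidal. A primitive $p$-th root of unity gives a map $\beta:\Lambda\to\Lambda(1)$ with $\omega(\beta)$ invertible. Define
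\[\Theta(M)={\rm cone}\bigl(\beta^*:\RHom(\Lambda(1),M)\to\omega(M)\bigr).\]
For $M=N(1)$, cancellation identifies $\beta^*$ with the isomorphism $\omega(N\otimes\beta)$. Together with (1) this gives
\begin{equation}\label{theta}
\Theta(N(1))=0,\qquad\Theta(M)\cong\Theta(s_0M)\cong\omega(s_0M).
\end{equation}

\begin{thm}[{\cite[Theorem 1.1]{L}}]\label{lawson}
Let $Z$ be a rationally connected complex variety. Then the cycle map $L_1H_j(Z)\to H_j(Z(\mathbb C),\Z)$ from the Lawson homology of one-cycles is an isomorphism for all $j\ge2$.
\end{thm}

\begin{corollary}\label{theta-point}
Let $Z$ be a dense open subset of a rationally connected variety over an algebraically closed field $k$ of characteristic zero. Then every $k$-point of $Z$ induces an isomorphism $\Theta(\Lambda)\cong\Theta(M(Z))$.
\end{corollary}

\begin{proof}
By \eqref{theta} we may assume that $Z$ is projective. By rigidity, $\Theta$ is unchanged under extensions of algebraically closed fields, so we may assume that $k=\mathbb C$. In homological degree $j$, the map $\beta^*$ is the cycle map
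\[{\rm CH}_1(Z,j-2;\Lambda)\to H_j(Z(\mathbb C),\Lambda).\]
For $j\ge2$ this is the Lawson cycle map with coefficients in $\Lambda$ \cite[\S9]{SV}. It is bijective by Theorem \ref{lawson}, since $Z$ is simply connected. For $j<2$ the source vanishes, while $H_1=0$ and $H_0=\Lambda$.
\end{proof}

A reduction by direct summands, as in the first part of the next proof, also appears in \cite[Proposition 2.1]{L}.

\begin{proposition}\label{curves}
Let $k$ be algebraically closed of characteristic zero. Let $f:X\to B$ be a smooth projective morphism of smooth quasi-projective $k$-schemes, with rationally connected fibres and a section $\sigma$. Let $M$ be the cone of $\sigma:M(B)\to M(X)$. Then
\[\RHom(M(V),s_0M)=0\]
for every smooth $k$-variety $V$ of dimension $\le1$.
\end{proposition}

\begin{proof}
We first show that $\Theta(M)=0$. By \eqref{theta} we may assume that $B$ is connected and finite \'etale over an open subset $U$ of an affine space. Let $Z\to U$ be the Weil restriction of $X$ along $B\to U$. Its geometric fibres are products of fibres of $f$. By \cite{GHS}, a smooth compactification of $Z$ is rationally connected.

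The diagram $Z\leftarrow Z\times_UB\to X$ defines a finite correspondence $\alpha$ from $Z$ to $X$. The graph of $f$ gives a decomposition $X\times_UB=X\sqcup X'$. Define a $B$-morphism $X\times_UB\to X$ as the identity on the first piece, and as the projection to $B$ followed by $\sigma$ on the second. It corresponds to a morphism $\gamma:X\to Z$. By construction, $\alpha\gamma-{\rm id}$ factors through $\sigma$. So
\[M(X)\xrightarrow{\gamma}M(Z)\xrightarrow{\alpha}M(X)\to M\]
is the natural split surjection, and $\Theta(M(Z))\to\Theta(M)$ is surjective on homology. This map is also zero. Indeed, by Corollary \ref{theta-point} we may test it on a point of the section of $Z\to U$ defined by $\sigma$, and $\alpha$ sends such a point into $\sigma(B)$. Hence $\Theta(M)=0$.

By \eqref{theta} we get $\omega(s_0M)=0$, which is the case $\dim V=0$. For $\dim V=1$ we may assume that $V$ is projective, by \ref{slices}(1),(2). The first part, applied to $V\times X\to V\times B$, gives
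\[\Theta(M(V)\otimes s_0M)\cong\Theta(M(V)\otimes M)=0.\]
Using duality for $V$, this vanishing, and the monoidality of $\omega$, we obtain
\begin{align*}
\RHom(M(V),s_0M)&\cong\RHom(\Lambda(1)[2],M(V)\otimes s_0M)\\
&\cong\omega(M(V))\otimes\omega(s_0M)[-2]=0.\qedhere
\end{align*}
\end{proof}

\subsection{Invariance on the generic fibre}

\begin{thm}\label{generic}
Let $f:X\to B$ be a dominant morphism of connected smooth projective $C$-varieties with rationally connected generic fibre. Then $f^*:E(B)\to E(X)$ is a quasi-isomorphism.
\end{thm}

\begin{proof}
By \eqref{compare} it suffices to show that $f^*$ is an almost isomorphism. By \ref{slices}(2) we may shrink $B$. So let $f$ be any smooth projective morphism in $\Sm$ with rationally connected fibres.

\emph{First case: $f$ has a section $\sigma$.} Let $M$ be the cone of $M(B)\to M(X)$, and let $M'$ be the cone of the map of free abelian sheaves $\Z[B]\to\Z[X]$. Forgetting the transfers and restricting along $M'\to s_0M$, we get $C^\circ$-linear maps
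\[\RHom_{\DM(C)}(s_0M,E)\to\RHom_{\rm Nis}(s_0M,E)\to\RHom_{\rm Nis}(M',E).\]
By Proposition \ref{motive}, both outer terms are the fibre of $\sigma^*:E(X)\to E(B)$, and the composition is an isomorphism.

The homology sheaves $\sF_j$ of $s_0M$ vanish for $j<0$. By Proposition \ref{curves}, applied over all algebraically closed extensions of $C$, they satisfy the hypothesis of Lemma \ref{negligible}. Since $E$ satisfies Nisnevich descent, $\RHom_{\rm Nis}(\sF_j,E)$ can be computed in presheaves. It is almost zero by Corollary \ref{ext}. Only finitely many $\sF_j$ contribute in each degree, so the middle term above is almost zero. Hence $\sigma^*$ and $f^*$ are almost isomorphisms.

\emph{General case.} We claim that $f$ is a disc cover. Let $H$ be a disc field, and let $F_0\subset H$ be as in the proof of Lemma \ref{negligible}. By \cite{GHS}, the image of $X(H)\to B(H)$ contains the dense subset $B(F_0)$. The image of the rational points under a proper morphism over a complete valued field is closed \cite[Theorem 1.3]{MB}. This proves the claim.

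By Theorem \ref{descent}, $E(B)$ is almost isomorphic to the total complex of the cosimplicial complex $(E(X^{[n]}))_{n\ge1}$. The first projection $X^{[n]}\to X$ has rationally connected fibres and the diagonal as a section. By the first case, restriction to the diagonals is a termwise almost isomorphism to the constant cosimplicial complex $E(X)$. The theorem follows.
\end{proof}

\subsection{Models and special fibres}
We return to the ring $R$ of the introduction, with fraction field $K$ and residue field $k$.

\begin{thm}\label{models}
Let $f:\sX\to\sB$ be as in Theorem \ref{thm2}. Then $f^*$ induces isomorphisms
\[R\Gamma(\sB,\sO)\cong R\Gamma(\sX,\sO),\qquad R\Gamma(\sB_k,W_n\sO)\cong R\Gamma(\sX_k,W_n\sO)\]
for all $n\ge1$, and likewise for $W\sO$.
\end{thm}

\begin{proof}
The first assertion is insensitive to faithfully flat extensions of discrete valuation rings. The data descend to $R\cap K_0$, for a finitely generated subfield $K_0\subset K$ containing a uniformizer. So we may assume that $R$ is the completion of a countable ring. The completed algebraic closure $C$ of $K$ is then as in \ref{conventions}.

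Let $Q$ be the cone of $R\Gamma(\sB,\sO)\to R\Gamma(\sX,\sO)$. It is a perfect complex of $R$-modules. By Proposition \ref{acyclic}, \eqref{compare} and Theorem \ref{generic}, the modules $H^i(Q/p)\otimes_RC^\circ$ are almost zero. Each is a finite sum of modules $C^\circ/\pi^m$ with $m\ge1$, and no such module is almost zero. Hence $Q/p=0$, and $Q=0$ by Nakayama's lemma.

Derived base change to $k$ gives the case $n=1$. The exact sequences of abelian sheaves
\[0\to\sO\xrightarrow{V^n}W_{n+1}\sO\to W_n\sO\to0\]
give the general case by induction. Finally, $R\Gamma(W\sO)=R\varprojlim R\Gamma(W_n\sO)$.
\end{proof}

\begin{corollary}\label{absolute}
Let $\sX$ be a projective semistable $R$-scheme with $\sX_K$ rationally connected. Then $R\Gamma(\sX,\sO)=R$, $R\Gamma(\sX_k,W_n\sO)=W_n(k)$ for all $n\ge1$, and $R\Gamma(\sX_k,W\sO)=W(k)$.
\end{corollary}

\begin{proof}
Take $\sB=\Spec R$.
\end{proof}

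\begin{corollary}\label{fano}
Let $S$ be an integral noetherian scheme whose function field has characteristic zero. Let $f:\sX\to S$ be smooth and projective with rationally connected generic fibre. Then $H^i(\sX_s,\sO)=0$ for all $s\in S$ and $i>0$, and $Rf_*\sO_\sX=\sO_S$. Moreover, Corollary \ref{cor1} holds.
\end{corollary}

\begin{proof}
If $k(s)$ has characteristic $p$, choose a discrete valuation ring dominating $\sO_{S,s}$ and apply Corollary \ref{absolute}. If $k(s)$ has characteristic zero, then $\sX_s$ is rationally connected and the vanishing is classical. The statement on $Rf_*\sO_\sX$ follows by cohomology and base change.

A smooth proper lift of a Fano variety has relatively ample anticanonical bundle. So it is projective, and its generic fibre is Fano, hence rationally connected \cite{KMM}. Corollary \ref{absolute} applies.
\end{proof}

\end{document}
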